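\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathsf{d}}

\title{Exact fractional instanton of the SU($N$) gauge theory\\
on twisted $\R\times\T^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lattice simulations on a long twisted box find lumps of fractional topological
charge that join degenerate vacua. The underlying classical solution has been
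known only numerically. We give an exact formula for the self-dual field of
charge $1/N$ on twisted $\R\times\T^3$, for every $N\ge2$ and every flat
three-torus. The field is a nonlinear superposition of abelian plane waves, one
for each primitive twisted momentum. The profile of each wave is the inverse
function of a ratio of two Jacobi theta functions. The resulting series has no
undetermined coefficient. We prove that it converges in the tail of the
instanton and that its Mittag-Leffler sum equals the gauge field everywhere,
including the core. For SU($3$) in a cubic box of side $L$, the charge per unit
time decays as $4.866\,L^{-1}e^{-4\pi|t|/3L}$, with the constant given in closed
form.
\end{abstract}

\section{Introduction}

An instanton of the SU($N$) gauge theory is a solution of $E=B$ with finite
action. It minimizes the action at a given topological charge
\begin{equation}
Q=\int dt\,q(t),\qquad q(t)=\frac1{4\pi^2}\int d^3x\,\tr E\cdot B .
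\end{equation}
On $\R^4$ this charge is an integer. Twisted boundary conditions allow
multiples of $1/N$~\cite{tH1,tH2}. On twisted $\R\times\T^3$ there are $N$
classical vacua~\cite{Witten}, and a solution with $Q=1/N$ describes tunneling
between two of them.

Itou~\cite{Itou} observed fractional lumps in SU($3$) Monte Carlo
configurations on a twisted $12^3\times60$ lattice at weak coupling. After
cooling, their charges were multiples of $1/3$ within a few percent, and the
phase of the Polyakov loop changed across them. The classical solution has also
been obtained by minimizing the lattice action, for SU($2$) in
Refs.~\cite{GGS,GG} and for larger $N$ in Refs.~\cite{Montero,DG}.

An analytic expression was already sought in Ref.~\cite{GG}, and to our
knowledge none has been found. A recent account~\cite{DP} lists two kinds of
analytic solution with $Q=1/N$: the BPS monopoles on $\R^3\times S^1$, and
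't~Hooft's constant fields on four-tori of tuned shape~\cite{tH2}. The latter
can be deformed in a power series around the tuned shape~\cite{GGP,GA,AP}, but
an infinite cylinder is not a small deformation.

The closest analytic results come from the Nahm transform. Van
Baal~\cite{vB} found that the dual of a unit-charge instanton on
$\R\times\T^3$ is a periodic array of Dirac monopoles. Twists were included in
Refs.~\cite{GAN,GGPB}, and the transform and its spectral curves were studied
rigorously in Refs.~\cite{Ch,CH,Yo}. To recover the instanton one has to solve
the Weyl equation in the monopole array, which Ref.~\cite{vB} singled out as the
main open problem. This has been done for finitely many
monopoles~\cite{CF,LP,BCQ}. For the related geometry $\R^2\times\T^2$, Hayashi
and Tanizaki~\cite{HT} recently evaluated the far field on a strongly
anisotropic torus, assuming a scaling ansatz.

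In this work we obtain the full gauge field on $\R\times\T^3$ without solving
that Weyl equation. Each rational direction of the torus defines a spectral
curve of the instanton. We compute all these curves, including their relative
phases, show that together they determine the field, and construct the field
that has these curves. The construction uses the linear system of
Refs.~\cite{Ward,BZ}, and it is a form of the plane-wave expansion of Bardeen
and of Rosly and Selivanov~\cite{Bardeen,RS}, in which the amplitudes are free
parameters. What is new is the determination of every amplitude for the
fractional instanton, the convergence proof, and the resulting global formula.

Section~\ref{sec:twist} reviews the boundary conditions and the classical
solutions. Section~\ref{sec:strategy} defines the series.
Section~\ref{sec:results} states and proves the main theorem and applies it to
the observables of Ref.~\cite{Itou}. Section~\ref{sec:summary} summarizes and
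lists open problems.

\section{Twisted boundary conditions on the three-torus}\label{sec:twist}

\subsection{Twisted momenta and the absence of zero-modes}

Let $\lambda_1,\lambda_2,\lambda_3$ be positively oriented periods of a flat
torus, with $\lambda_1,\lambda_2$ in the plane $x_3=0$. Define $b_i$ by
$b_i\cdot\lambda_j=2\pi\delta_{ij}$. We call an $N\times N$ matrix function
\emph{twisted} if
\begin{equation}\label{eq:twist}
f(x+\lambda_j)=\Omega_jf(x)\Omega_j^\dagger,\qquad
\Omega_1\Omega_2=e^{2\pi i/N}\Omega_2\Omega_1,\qquad \Omega_3=1,
\end{equation}
with constant $\Omega_j\in$ SU($N$). A change of periods brings any 't~Hooft
flux whose components have no common factor with $N$ to this form. The setup
of Ref.~\cite{Itou} is the cubic torus with $N=3$.

The momenta $k=(n_1b_1+n_2b_2)/N+n_3b_3$, $n_j\in\Z$, form a lattice $\Lambda$
with cell volume $V$. An orthogonal basis of twisted functions is
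\begin{equation}
e_k(x)=e^{-i\pi n_1n_2/N}\,\Omega_2^{n_1}\Omega_1^{-n_2}\,e^{ik\cdot x},
\qquad k\in\Lambda .
\end{equation}
With $d=-b_3/N$, the product rule is
\begin{equation}\label{eq:product}
e_ke_{k'}=e^{i\theta(k,k')/2}e_{k+k'},\qquad
\theta(k,k')=\frac{2\pi}{N}(n_1n_2'-n_2n_1')=-\frac{2\pi}{V}\det(d,k,k').
\end{equation}
The matrix $e_k$ is scalar if $n_1\equiv n_2\equiv0$ mod $N$, and traceless
otherwise. In particular, a traceless field has no mode of zero momentum.

\subsection{Classical solutions with twisted boundary conditions}

We write $D_\mu=\partial_\mu+iA_\mu$ with $A_\mu$ Hermitian, traceless and
twisted, and $E_j=F_{0j}$. In the gauge $A_0=0$, the equation $E=B$ reads
\begin{equation}\label{eq:SD}
\partial_tA=\curl A+iA\times A .
\end{equation}
There are $N$ flat connections. Center transformations permute them, and the
Polyakov loop $P=N^{-1}\tr\mathrm{P}\exp(i\int_{\lambda_3}A)$ distinguishes
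them. As U($N$) fields they are gauge equivalent to the constants $A=l\,d$,
$l=0,\dots,N-1$. They have no zero-modes, so a finite-action solution of
Eq.~\eqref{eq:SD} tends to one of them at each end, exponentially and with all
derivatives~\cite[Ch.~4]{DonBook}. Its charge is a multiple of $1/N$. By a
gauge transformation and a center transformation we always arrange that
$A\to0$ as $t\to+\infty$.

Our theorem applies to every solution with $Q=1/N$. That there is one follows
from standard results. Take a generic flat four-torus close to
$S^1_\ell\times\T^3$, oriented so that our equation is $F^+=0$. Let $c$ be a
constant two-form with periods $\pm1$ on the $(1,2)$ and $(t,3)$ faces and zero
on the others. Choose the signs so that $c^2=2$ and so that the class $-c$ gives
the twist~\eqref{eq:twist}. The self-dual part of $c$ defines a K\"ahler
structure in which $c$ is a principal polarization. Generically the
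N\'eron--Severi group is $\Z c$, so the torus is the Jacobian of a curve of
genus two and stability does not depend on the K\"ahler class. The Picard
bundle of degree $N+1$ has Chern character $N-c$ and is
stable~\cite{Kempf,EL}. It therefore carries a Hermitian Yang--Mills
connection~\cite{Don}, whose traceless part solves $F^+=0$ with
$Q=c^2/2N=1/N$.

Now let $\ell\to\infty$. Since $Q<1$, no instanton can bubble off, and the
curvature stays bounded. Its maximum cannot tend to zero, because the
exponential decay near a vacuum would then force the field to be flat.
Centering at the maximum and using Uhlenbeck compactness~\cite{Uhl}, we obtain
a solution on $\R\times\T^3$ with $0<Q\le1/N$, and hence $Q=1/N$.

\section{Construction strategy}\label{sec:strategy}

\subsection{Plane waves and their profiles}

Let $\cP$ be the set of primitive vectors $p\in\Lambda$ for which $e_p$ is not
scalar. It contains $-p$ together with $p$, and it does not contain $\pm b_3$.
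For $p\in\cP$ put
\begin{equation}
\zeta_p=\frac{p_1+ip_2}{|p|+p_3},\qquad
\eps_p=\frac{\big(1-\zeta_p^2,\ i(1+\zeta_p^2),\ -2\zeta_p\big)}{1+|\zeta_p|^2},
\qquad Z_p=e^{-|p|t}e_p(x).
\end{equation}
The frame $(\Re\eps_p,\Im\eps_p,p/|p|)$ is orthonormal and right-handed. For
any power series $\eta$, the abelian plane wave
$A=\frac12\bar\eps_p\,\eta(Z_p)$ solves Eq.~\eqref{eq:SD}. We now choose the
profile $\eta$.

Projection along $p$ gives a lattice $\Lambda_p=\eps_p\cdot\Lambda$ in
$\mathbb C$, of cell area $V/|p|$, and a point $\delta_p=\eps_p\cdot d$. Write
\begin{equation}
\Lambda_p=w(\Z+\tau\Z),\qquad \Im\tau>0,\qquad \delta_p=w(s_1+s_2\tau),
\qquad s_1,s_2\in\tfrac1N\Z .
\end{equation}
By Eq.~\eqref{eq:product}, $e_{jp}$ is scalar exactly when
$j\delta_p\in\Lambda_p$. In particular $\delta_p\notin\Lambda_p$. Let
$\vartheta_1(\nu)=\vartheta_1(\nu|\tau)$ be the odd Jacobi theta function,
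with zeros at $\Z+\tau\Z$, and define
\begin{equation}\label{eq:X}
X_p(\eta)=-\exp\Big(2\pi is_2\,\frac{\eta-\delta_p/2}{w}\Big)\,
\frac{\vartheta_1(\eta/w)}{\vartheta_1\big((\delta_p-\eta)/w\big)} .
\end{equation}
Shifts of $\eta$ by $w$ and $w\tau$ multiply $X_p$ by $e^{2\pi is_2}$ and
$e^{-2\pi is_1}$. Thus $X_p$ is the unique meromorphic function with periodic
modulus, simple zeros on $\Lambda_p$, simple poles on $\delta_p+\Lambda_p$, no
other zeros or poles, and $X_p(\delta_p/2)=-1$. It does not depend on the
choice of $w$ and $\tau$.

The profile $\eta_p$ is the inverse function of $X_p$ near the origin. By
Lagrange inversion,
\begin{equation}\label{eq:c}
\eta_p(X)=\sum_{j\ge1}c_{p,j}X^j,\qquad
c_{p,j}=\frac1j\Res_{\eta=0}X_p(\eta)^{-j},\qquad
c_{p,1}=-w\,e^{\pi is_2\delta_p/w}\,\frac{\vartheta_1(\delta_p/w)}{\vartheta_1'(0)} .
\end{equation}
It enters the solution through the matrix function
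\begin{equation}\label{eq:phi}
\varphi_p(t,x)=\frac1{|p|+p_3}\sum_{j\ge1}\frac{c_{p,j}}{j}\,Z_p^{\,j}.
\end{equation}
If $e_{jp}$ is scalar, then $X_p^{-j}$ is elliptic with a single pole per cell,
and so $c_{p,j}=0$. Hence $\varphi_p$ is traceless.

\subsection{Superposition of the waves}

We define a row vector $v$ and a matrix $M$, indexed by pairs $(p,r)$ with
$p\in\cP$ and $r=0,1,\dots$, whose entries are $N\times N$ matrix functions:
\begin{equation}\label{eq:M}
v_{pr}=\frac{\varphi_p^{\,r+1}}{(r+1)!},\qquad
M_{p'r',\,pr}=\sum_{s\ge0}\binom{r'+s}{s}
\frac{\varphi_p^{\,r+s+1}}{r!\,s!\,(r+s+1)\,(\zeta_p-\zeta_{p'})^{r'+s+1}} .
\end{equation}
For $p'=p$ we set $M_{p'r',pr}=0$. Let
\begin{equation}\label{eq:K}
u=\sum_{n\ge0}vM^n,\qquad
K=\sum_{p}u_{p0}=\sum_p\varphi_p+\sum_{p'\ne p}
\frac{\varphi_{p'}\varphi_p}{\zeta_p-\zeta_{p'}}+\cdots .
\end{equation}
With $S_1=-i\partial_1-\partial_2$ and $S_2=\partial_t+i\partial_3$, the field
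in a complex gauge is
\begin{equation}\label{eq:Atilde}
i\tilde A_0=\tilde A_3=-\tfrac12S_1K,\qquad
\tilde A_1=i\tilde A_2=-\tfrac12S_2K .
\end{equation}
To reach the temporal gauge, we iterate
$h=1-\frac12\int_t^\infty(S_1K)\,h\,dt'$ and put
\begin{equation}\label{eq:series}
A^\star=h^{-1}\tilde Ah-ih^{-1}\nabla h=\sum_m a_m(x)\,e^{-mt}.
\end{equation}
The exponents $m$ are the finite sums of lengths $|p|$, and only finitely many
lie below any bound. Each $a_m$ is therefore a trigonometric polynomial,
obtained from finitely many of the numbers~\eqref{eq:c} by finitely many
algebraic operations.

\section{Results}\label{sec:results}

\begin{theorem}
Let $N\ge2$, let $\T^3$ be any flat torus with the twist~\eqref{eq:twist}, and
let $A$ be any smooth self-dual field of charge $1/N$ on $\R\times\T^3$. After
a translation, a gauge transformation and a center transformation, $A_0=0$ and
the following hold.
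\begin{enumerate}
\item[(i)] There is a $t_0$ such that the series~\eqref{eq:series} converges
absolutely to $A$ for $t>t_0$.
\item[(ii)] Uniformly on $\R\times\T^3$, with error $O(\kappa)$,
\begin{equation}\label{eq:ML}
A(t,x)=\lim_{\kappa\to0^+}\sum_m\frac{a_m(x)\,e^{-mt}}{\Gamma(1+\kappa m)} .
\end{equation}
\item[(iii)] For every sufficiently small $\kappa>0$ and all $(t,x)$,
\begin{equation}\label{eq:Borel}
A(t,x)=\int_0^\infty ds\;e^{-s}\sum_m
\frac{a_m(x)\,e^{-mt}\,s^{\kappa m}}{\Gamma(1+\kappa m)} .
\end{equation}
\end{enumerate}
The sums in Eqs.~\eqref{eq:ML} and~\eqref{eq:Borel} converge absolutely for
all $t$.
\end{theorem}

In \S\ref{sec:conv} we show that the series is a solution for large $t$. In
\S\ref{sec:nahm} and \S\ref{sec:spec} we compute the spectral curves of $A$. In
\S\ref{sec:ident} we use them to prove $A=A^\star$, and in \S\ref{sec:sum} we
continue the formula to all $t$.

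\subsection{Convergence and self-duality}\label{sec:conv}

\begin{lemma}\label{lem:series}
For large $t$ the series~\eqref{eq:series} converges absolutely with all
derivatives. It defines a traceless, possibly complex, solution of
Eq.~\eqref{eq:SD}. For each $p\in\cP$ there is a smooth twisted function $U_p$,
tending to $1$ as $t\to\infty$, such that, as operators,
\begin{equation}\label{eq:conj}
\eps_p\cdot(-i\nabla+A^\star)\,U_p=U_p\,\big(-i\eps_p\cdot\nabla+\eta_p(Z_p)\big).
\end{equation}
\end{lemma}

\begin{proof}
We use units in which the shortest nonzero vector of $\Lambda$ has length one.
Constants $C$ depend only on $N$ and the torus.

\emph{Size of the profiles.}
Choose $w$ to be a shortest vector of $\Lambda_p$. Since
$|\eps_p\cdot k|=|p\times k|/|p|$, we have $1/(C|p|)\le|w|\le C$ and
$\sqrt3/2\le\Im\tau\le C|p|$. The function
$g(\nu)=\log|\vartheta_1(\nu)|-\pi(\Im\nu)^2/\Im\tau$ is doubly periodic, and
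\begin{equation}\label{eq:logX}
\log|X_p(\eta)|=g(\eta/w)-g\big((\eta-\delta_p)/w\big).
\end{equation}
The series for $\vartheta_1$ gives $g\le C$ everywhere. The product formula
gives $g\ge-\frac\pi4\Im\tau-C$ on $|\nu|=1/4$. Evaluating the residue in
Eq.~\eqref{eq:c} on that circle, we find $|c_{p,j}|\le e^{Cj|p|}$. Also
$(|p|+p_3)^{-1}\le C|p|$, because $p_1^2+p_2^2\ge1/C$.

Consider the Banach algebra of series $\sum f_{m,k}e^{-mt}e_k$ with
$|k|\le m$, normed by $\sum|f_{m,k}|e^{-mt_0}$. Its elements can be
differentiated term by term for $t>t_0$. For large $t_0$ we have shown that
\[
\|\varphi_p\|\le\rho_p:=e^{-|p|(t_0-C)} .
\]

\emph{Convergence.}
Distinct primitive vectors make an angle of at least $1/(C|p||p'|)$. Hence
$\Delta:=2/|\zeta_p-\zeta_{p'}|\le C|p||p'|$. Take $t_0$ so large that
$C|p|\rho_p\le1$ for all $p$. Then $\rho_p\Delta\le|p'|$ and
$\rho_{p'}\Delta\le|p|$. Since $\binom{r'+s}{s}\le2^{r'+s}$,
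\[
\|M_{p'r',pr}\|\le\frac{\rho_p^{\,r+1}}{r!}\,\Delta^{r'+1}e^{|p'|}.
\]
With the weights $W_{pr}=\rho_p^{\,r+1/2}/r!$, this gives
\[
\sum_{p',r'}W_{p'r'}\|M_{p'r',pr}\|\le W_{pr}\;
C\rho_p^{1/2}|p|e^{|p|}\sum_{p'}\rho_{p'}^{1/2}|p'|e^{|p'|}\le\tfrac12W_{pr}
\]
for large $t_0$. As $\|v_{pr}\|\le W_{pr}$, the series~\eqref{eq:K} converges
absolutely and $\|u_{pr}\|\le2W_{pr}$. After we increase $t_0$, the series for
$h^{\pm1}$ and $A^\star$ converge too.

These bounds hold uniformly when $\cP$ is replaced by a subset. We may therefore
prove the remaining identities for a finite subset and pass to the limit.

\emph{The linear system.}
Put $\Psi(\zeta)=1+\sum_{p,r}u_{pr}(\zeta-\zeta_p)^{-r-1}$. Fix $p$ and let
$y=\zeta-\zeta_p$. The part of $\Psi$ that is regular at $y=0$ is
$\sum_sR_sy^s$, where
\[
R_s=\delta_{s0}+(-1)^s\sum_{p'\ne p}\sum_{r'}\binom{r'+s}{s}
\frac{u_{p'r'}}{(\zeta_p-\zeta_{p'})^{r'+s+1}} .
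\]
The equation $u=v+uM$ says that
$u_{pr}=\sum_s(-1)^sR_s\varphi_p^{r+s+1}/[r!\,s!\,(r+s+1)]$. We now use
\[
1+\sum_{r\ge0}\frac{(-1)^s\xi^{r+s+1}}{r!\,s!\,(r+s+1)}
=e^{\xi}\sum_{j=0}^s\frac{(-\xi)^j}{j!},
\]
which follows by differentiating in $\xi$. With $\xi=\varphi_p/y$ it gives
\begin{equation}\label{eq:RH}
\Psi=Y_p\,e^{\varphi_p/y},\qquad
Y_p=\sum_sR_s\sum_{j=0}^s\frac{(-\varphi_p)^j}{j!}\,y^{s-j},
\end{equation}
and $Y_p$ is holomorphic near $y=0$. Since $\tr\varphi_p=0$, the function
$\det\Psi$ is holomorphic on the whole $\zeta$ sphere. So $\det\Psi=1$, each
$Y_p$ is invertible, and $K$, which is the coefficient of $1/\zeta$ at
infinity, is traceless.

With $\sigma$ the Pauli matrices, define the pair of vector fields
\[
\mathcal L(\zeta)=(\partial_t-i\sigma\cdot\nabla)\binom{1}{\zeta}
=\mathcal L(0)+\zeta S,\qquad S=\binom{S_1}{S_2}.
\]
A gauge field obeys $E=B$ exactly when the two covariant versions of these
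vector fields commute for all $\zeta$. For the field~\eqref{eq:Atilde}, they are
$\mathcal L(\zeta)-SK$.

Because $\mathcal L(\zeta_p)Z_p=0$, we have
$\mathcal L(\zeta)\varphi_p=yS\varphi_p$, and this commutes with $\varphi_p$.
Equation~\eqref{eq:RH} then yields
\begin{equation}\label{eq:Lax}
(\mathcal L\Psi)\Psi^{-1}=(\mathcal LY_p)Y_p^{-1}+Y_p(S\varphi_p)Y_p^{-1}.
\end{equation}
The left side is thus regular at every $\zeta_p$. By Liouville's theorem it
equals its value $SK$ at infinity. Hence $(\mathcal L-SK)\Psi=0$, and
$\tilde A$ is self-dual.

At $\zeta=\zeta_p$, Eq.~\eqref{eq:Lax} is the operator identity
$(\mathcal L-SK)Y_p=Y_p(\mathcal L-S\varphi_p)$. Contract it with the row
$(-\zeta_p,1)/(1+|\zeta_p|^2)$ and use
\[
(S_2-\zeta_pS_1)Z_p=-2|p|Z_p,\qquad 1+|\zeta_p|^2=\frac{2|p|}{|p|+p_3}.
\]
The result is Eq.~\eqref{eq:conj} with $U_p=h^{-1}Y_p(\zeta_p)$. The series
$Y_p(\zeta_p)=\sum_sR_s(-\varphi_p)^s/s!$ converges by the bounds above,
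uniformly in the subset, and its constant term is $1$.
\end{proof}

\subsection{Polyakov loop and the dual monopole}\label{sec:nahm}

From now on $A$ is a solution with $Q=1/N$. It tends to $0$ as $t\to+\infty$
and to the vacuum $l\,d$ as $t\to-\infty$, where $0\le l<N$. We need its Nahm
transform~\cite{vB,GAN,GGPB}. We go through the derivation because the phases
matter.

Let $T=-i\nabla+A$ act on twisted functions, with $A$ multiplying from the
left. This is the coupling to $N$ flavors with a compensating flavor twist. For
$z\in\R^3$ put
\[
\cD_z=-\partial_t+\sigma\cdot(T-z).
\]
If $z\notin\Lambda\cup(l\,d+\Lambda)$, this operator is Fredholm. The limiting
operators on $\T^3$ have symmetric spectra, so the index theorem~\cite{APS}
gives index $NQ=1$. By self-duality,
$\cD_z\cD_z^\dagger=-\partial_t^2+(T-z)^2$. This has an inverse $G$ that
commutes with $\sigma$. So $\cD_z$ has one normalized zero-mode $\psi_z$, which
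decays exponentially. Define
\[
\Phi(z)=\langle\psi_z,t\psi_z\rangle,\qquad
\alpha(z)=i\langle\psi_z,\nabla_z\psi_z\rangle .
\]
The part of $\partial\psi/\partial z_j$ orthogonal to $\psi$ is
$\cD^\dagger G\sigma_j\psi$, and $\cD(t\psi)=-\psi$. Therefore
\begin{equation}\label{eq:Bog}
\curl\alpha=-2\langle\psi,G\sigma\psi\rangle=\nabla\Phi .
\end{equation}
Right multiplication by $e_k$ shifts $z$ by $k$, so that
\begin{equation}\label{eq:chi}
\psi_{z-k}\,e_k=e^{i\chi_k(z)}\psi_z
\end{equation}
for some phase $\chi_k$. Thus $\Phi$ is harmonic and $\Lambda$-periodic.

\emph{Singularities.}
Let $z$ be small and fix $0<\epsilon<1$. There is a time $t_z=O(\log(1/|z|))$
after which $\|\sigma\cdot A\|\le\epsilon|z|$. Split $\psi(t)=\psi_++\psi_-$
according to the sign of $\sigma\cdot(-i\nabla-z)$, whose gap is $|z|$. For
$t>t_z$ the Weyl equation gives
\[
\partial_t\big(\|\psi_-\|^2-\|\psi_+\|^2\big)\le-2(1-\epsilon)|z|\,\|\psi(t)\|^2 .
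\]
Integrating, we get
$2(1-\epsilon)|z|\int_t^\infty\|\psi\|^2\le\|\psi(t)\|^2$. The weight of $\psi$
beyond time $t$ is then at most $e^{-2(1-\epsilon)|z|(t-t_z)}$, and so
\[
\Phi(z)\le t_z+\frac1{2(1-\epsilon)|z|}.
\]
The same argument at $t\to-\infty$ bounds $\Phi$ from below in terms of the
distance to $l\,d+\Lambda$. Hence $\Phi$ has at most Coulomb singularities, and
their total charge on $\R^3/\Lambda$ is zero.

If $l\neq0$, the singular parts are $\nu/(2|z|)$ and $-\nu/(2|z-l\,d|)$, and
the bounds give $0\le\nu\le1$. By Eq.~\eqref{eq:Bog}, $\nabla\Phi$ is the
curvature of a line bundle, so $\nu$ is $0$ or $1$. If $l=0$ there is no
singularity, and we put $\nu=0$. We fix the origin of time by requiring $\Phi$
to have zero mean. Then $\Phi$ is odd about the point $z_0=l\,d/2$.

\emph{Phases.}
Let $J$ be the unit current along the segments from $k$ to $k+l\,d$,
$k\in\Lambda$. These are the Dirac strings. The field $\nabla\Phi+2\pi\nu J$ is
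divergence free and even about $z_0$, with mean $\beta=2\pi\nu l\,d/V$. Let
$\alpha_0$ be the periodic, divergence-free, zero-mean solution of
\[
\curl\alpha_0=\nabla\Phi+2\pi\nu J-\beta .
\]
It is odd about $z_0$. The complement of the strings is simply connected, so we
can choose the phase of $\psi_z$ there such that
$\alpha=\alpha_0+\frac12\beta\times(z-z_0)$.

Equation~\eqref{eq:chi} implies $\nabla\chi_k=\alpha(z)-\alpha(z-k)$. Hence
\[
\chi_k(z)=\tfrac12\det(\beta,k,z-z_0)+\gamma_k
\]
with constants $\gamma_k$. Applying Eq.~\eqref{eq:chi} twice and using
Eq.~\eqref{eq:product}, we find
\[
\gamma_k+\gamma_{k'}-\gamma_{k+k'}\equiv\tfrac12(1-\nu l)\,\theta(k,k')
\pmod{2\pi}.
\]
The left side is symmetric in $k,k'$ and $\theta$ is antisymmetric. So
$\nu l\equiv1$ mod $N$, which forces $\nu=l=1$. In particular,
\begin{equation}\label{eq:jump}
P(-\infty)=e^{-2\pi i/N},\qquad P(+\infty)=1 .
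\end{equation}
It also follows that $e^{i\gamma_k}$ is a character of $\Lambda$. Translating
the instanton by $x_0$ adds $k\cdot x_0$ to $\gamma_k$. We fix the spatial
origin by requiring $\gamma_k=0$.

\subsection{Spectral curves}\label{sec:spec}

Fix $p\in\cP$ and let $n=p/|p|$ and $\eta=\eps_p\cdot z$. If
$\eta\notin\Lambda_p\cup(\delta_p+\Lambda_p)$, the line through $z$ in the
direction $n$ misses the monopoles. Define the complexified holonomy
\begin{equation}\label{eq:H}
H_p(z)=\exp\Big(i\chi_p(z)-\int_{-|p|}^0(\Phi+in\cdot\alpha)(z+sn)\,ds\Big).
\end{equation}
It does not depend on the phase of $\psi_z$, so it extends continuously to
lines that cross a string.

\begin{lemma}\label{lem:hol}
$H_p(z)=X_p(\eta)$.
\end{lemma}

\begin{proof}
Let $F(z)=\int_{-|p|}^0\Phi(z+sn)\,ds=-\log|H_p|$. By Eq.~\eqref{eq:Bog}, the
derivative of $\arg H_p$ along a vector $y$ is $-\nabla F\cdot(y\times n)$.
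Thus $H_p$ depends only on $\eta$ and satisfies the Cauchy--Riemann equations.

On $\mathbb C/\Lambda_p$ the function $-F$ has zero mean. Its Laplacian
consists of point sources of strength $2\pi$ at $0$ and $-2\pi$ at $\delta_p$.
By Eq.~\eqref{eq:logX}, the same is true of $\log|X_p|$. So $H_p/X_p$ is a
constant phase, and it remains to show that $H_p(z_0)=-1$.

Take a small $y\ne0$ orthogonal to $p$ and $d$. Let $I(y)$ be the integral of
$\alpha_0$ along the closed geodesic of $\R^3/\Lambda$ through $z_0+y$ in the
direction $n$. This geodesic misses the string. As $y\to0$, the contributions
of $F$, of $\chi_p$ and of the linear part of $\alpha$ tend to zero. Hence
$H_p(z_0)=\lim e^{-iI(y)}$.

Since $\alpha_0$ is odd, $I(-y)=-I(y)$. Stokes' theorem on the strip between
the two geodesics gives $2I(y)\to\pm2\pi\mathcal N$. Here $\mathcal N$ is the
number of points at which the geodesic through $z_0$ meets the string. The
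reflection $z\mapsto d-z$ permutes these points, and the only point of the
string that it fixes is $z_0$. So $\mathcal N$ is odd and $H_p(z_0)=-1$.
\end{proof}

Right multiplication by $e_p$ is unitary and commutes with $\eps_p\cdot T$.
Diagonalizing it decomposes the twisted $L^2$ functions on $\T^3$ into fibers
$\mathcal H_\xi$. Concretely, $\mathcal H_\xi$ is the $\ell^2$ space spanned by
the $e_k$ modulo the relations $e_ke_p=e^{i\xi}e_k$. On it,
$-i\eps_p\cdot\nabla$ is normal with simple eigenvalues $\Lambda_p$. The term
$\eps_p\cdot A$ is a bounded perturbation, with norm at most the $\ell^1$ norm
of its Fourier coefficients. For large $t$, therefore, $\eps_p\cdot T$ has
exactly one eigenvalue near zero on $\mathcal H_\xi$. We call it
$\mathcal E_p[A](t,\xi)$.

\begin{lemma}\label{lem:spec}
For large $t$, $\ \mathcal E_p[A](t,\xi)=\eta_p(e^{-|p|t+i\xi})$.
\end{lemma}

This is an instance of the relation between the spectral curves of an instanton
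and of its Nahm transform; compare Ref.~\cite{CH}. We give a direct proof.

\begin{proof}
Take $z$ as in Eq.~\eqref{eq:H}. The operators
$\partial=\partial_t+n\cdot(T-z)$ and $\cB=\eps_p\cdot T-\eta$ commute by
self-duality. Put $\sd f=(\partial f,\cB f)$. In the spinor basis adapted to
$(\eps_p,n)$,
\[
\cD_z\omega=(\sd^\dagger\omega,\ \cB\omega_1-\partial\omega_2),\qquad
\cD_z^\dagger(f,0)=\sd f .
\]
Call $\omega$ closed if $\cB\omega_1=\partial\omega_2$. The projector onto
$\psi_z$ is $1-\cD^\dagger G\cD$, so a closed $\omega$ satisfies
\begin{equation}\label{eq:Hodge}
\omega=\langle\psi_z,\omega\rangle\,\psi_z+\sd(G\sd^\dagger\omega).
\end{equation}

The operator $\cB$ is invertible for large $|t|$. Let $\varrho(t)$ be a smooth
cutoff supported in that region and equal to one near $t=\pm\infty$. Then
$\omega=\psi_z-\sd(\varrho\,\cB^{-1}\psi_{z,2})$ is closed, has compact support
in $t$, and obeys $\langle\psi_z,\omega\rangle=1$.

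For real $s$, the pair $e^{st}\omega$ is closed at the point $z+sn$. Write
$\psi=\psi_{z+sn}$ and $c(s)=\langle\psi,e^{st}\omega\rangle$. Differentiating
$\sd^\dagger\psi=0$ gives $\sd^\dagger(\partial_s\psi+t\psi)=0$. With
Eq.~\eqref{eq:Hodge} at $z+sn$, this yields
\[
c'(s)=\langle\partial_s\psi+t\psi,\,e^{st}\omega\rangle
=(\Phi+in\cdot\alpha)\,c(s).
\]
Integrate from $0$ to $-|p|$, multiply by $e_p$ from the right, and use
Eq.~\eqref{eq:chi}. We obtain
\begin{equation}\label{eq:eig}
\omega\,\big(Z_p-H_p(z)\big)=\sd f
\end{equation}
for some smooth $f\in L^2$.

Right multiplication by $Z_p$ commutes with $\sd$, and on the fiber $(t,\xi)$
it is the number $Z=e^{-|p|t+i\xi}$. Suppose that $\cB$ were invertible on the
fiber where $Z=H_p(z)$. It would then be invertible on nearby fibers, and there
$f/(Z-H_p)=\cB^{-1}\omega_2$ would be smooth. Away from that fiber,
$1/(Z-H_p)$ is bounded. So $\omega=\sd\big(f/(Z-H_p)\big)$ with a
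square-integrable argument, which contradicts
$\langle\psi_z,\omega\rangle=1$.

Hence $\eta$ is an eigenvalue of $\eps_p\cdot T$ on the fiber
$Z=H_p(z)=X_p(\eta)$. As $\eta$ runs over a small punctured disc, $X_p(\eta)$
covers a punctured neighborhood of zero. On those fibers $\eta$ must be the
unique small eigenvalue.
\end{proof}

\subsection{Identification with the fractional instanton}\label{sec:ident}

Apply Eq.~\eqref{eq:conj} to the vector $e_0\in\mathcal H_\xi$. It shows that
$\mathcal E_p[A^\star]=\eta_p(e^{-|p|t+i\xi})$ for large $t$. By
Lemma~\ref{lem:spec}, the fields $A$ and $A^\star$ have the same
$\mathcal E_p$. Part~(i) of the theorem now follows from the next lemma.

\begin{lemma}
Let $A$ and $A^\star$ be traceless, possibly complex, solutions of
Eq.~\eqref{eq:SD} for $t>t_0$ that decay exponentially with all derivatives.
Suppose that for each $p\in\cP$ we have $\mathcal E_p[A]=\mathcal E_p[A^\star]$
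at all large $t$. Then $A=A^\star$.
\end{lemma}

\begin{proof}
We work in the Sobolev space $H^2(\T^3)$. It is an algebra, its norm controls
the $\ell^1$ norm of the Fourier coefficients, and $\curl$ is self-adjoint on
it. The eigenvalues of $\curl$ are $0$ and $\pm|k|$. The difference
$f=A-A^\star$ obeys
\[
\partial_tf=\curl f+\mathcal V(t)f,\qquad\|\mathcal V(t)\|\le Ce^{-\gamma t}
\]
for some $\gamma>0$. Suppose $f\ne0$ at some time.

First, $f$ cannot decay faster than every exponential. This is the standard
argument of Ref.~\cite{AN}. With $\hat f=f/\|f\|$ and
$\mu=-\langle\hat f,\curl\hat f\rangle$,
\[
\partial_t\mu=-2\|(\curl+\mu)\hat f\|^2
-2\Re\langle(\curl+\mu)\hat f,\mathcal V\hat f\rangle\le\tfrac12\|\mathcal V\|^2 .
\]
So $\mu$ is bounded above, while
$\partial_t\log\|f\|\ge-\mu-\|\mathcal V\|$.

Let $m\in(0,\infty)$ be the supremum of the exponential decay rates of $f$.
Choose $m'\in(m,m+\gamma)$ such that $-\curl$ has no eigenvalue in $(m,m']$.
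Apply Duhamel's formula, from a fixed time for the modes that decay faster than
$e^{-m't}$ and from infinity for the others. It gives
\[
f=e^{-mt}\sum_{|k|=m}\tfrac12f_k\,\bar\eps_k\,e_k+O(e^{-m't}),
\]
where $\eps_k$ is the polarization vector for the direction of $k$. Slower
modes are absent, and some $f_k$ is nonzero, by the definition of $m$. Since
$f$ is traceless, this $k$ equals $jp$ for some $p\in\cP$ and $j\ge1$.

A simple eigenvalue depends analytically on a bounded perturbation. Therefore
\[
\mathcal E_p[A]-\mathcal E_p[A^\star]
=\langle e_0,(\eps_p\cdot f)\,e_0\rangle_{\mathcal H_\xi}
+O\big((\|A\|+\|A^\star\|)\,\|f\|\big).
\]
Only momenta parallel to $p$ contribute to the first term. The mode $-jp$ drops
out, because $\eps_p\cdot\bar\eps_{-p}=0$. The difference is thus
$e^{-mt}\big(f_{jp}e^{ij\xi}+o(1)\big)$, which contradicts the hypothesis.
\end{proof}

\subsection{Summation through the core}\label{sec:sum}

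The curvature of $A$ is bounded. On balls of a fixed radius there are then
Coulomb gauges with uniform bounds~\cite{Uhl}. In these gauges the field
equation is an analytic elliptic system, and analytic regularity~\cite{Morrey}
gives $|D_t^{\,n}E|\le C^{n+1}n!$ on the whole cylinder. In the temporal gauge
$D_t=\partial_t$ and $E=\partial_tA$. So $A(t,x)$ extends to a bounded
holomorphic function of $t$ in a strip $|\Im t|<b$, uniformly in $x$. By
part~(i), it equals the series~\eqref{eq:series} in the part of the strip where
$\Re t>t_0$.

We now apply the classical summation method of Mittag-Leffler~\cite{Hardy}. Let
$A_\kappa(t)$ be the sum in Eq.~\eqref{eq:ML}. It is entire in $t$, because
$\Gamma(1+\kappa m)$ grows faster than any exponential of $m$. Let $\mathcal C$
be the Hankel contour made of the arc $|s|=1$, $|\arg s|\le3\pi/4$, and the two
rays $\arg s=\pm3\pi/4$, $|s|\ge1$. Assume $3\pi\kappa/4<b$. For real $t>t_0$,
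Hankel's formula for $1/\Gamma$, used term by term, gives
\begin{equation}\label{eq:Hankel}
A_\kappa(t)=\frac1{2\pi i}\int_{\mathcal C}e^s\,A(t+\kappa\log s)\,\frac{ds}s .
\end{equation}
Both sides are holomorphic in the strip $|\Im t|<b-3\pi\kappa/4$, so they agree
throughout it, and $A_\kappa$ is bounded there.

For real $t$ and small $\kappa$, Cauchy's estimate gives
$|A(t+\kappa\log s)-A(t)|\le C\kappa|\log s|$. Equation~\eqref{eq:Hankel} then
yields $|A_\kappa-A|\le C\kappa$. This proves part~(ii).

The right side of Eq.~\eqref{eq:Borel} is
$\int_0^\infty e^{-s}A_\kappa(t-\kappa\log s)\,ds$, which is holomorphic in the
same strip. For real $t>t_0$ we may integrate term by term, and the result is
$A(t)$. By analytic continuation the equality holds for all real $t$. This
proves part~(iii) and completes the proof of the theorem.\qed

\subsection{Local topological charge and tunneling}

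The observables of Ref.~\cite{Itou} are $q(t)$ and the Polyakov loop. Both are
bounded and holomorphic in a strip, so the argument of \S\ref{sec:sum} applies
to their series as well. For example, for all real $t$,
\begin{equation}\label{eq:q}
q(t)=\lim_{\kappa\to0^+}\frac1{4\pi^2}\sum_{m,m'}
\frac{mm'\,e^{-(m+m')t}}{\Gamma\big(1+\kappa(m+m')\big)}
\int_{\T^3}\tr a_m\cdot a_{m'} .
\end{equation}
The formula has no free parameter. The absence of a size modulus at charge
$1/N$ is a by-product, as is the jump~\eqref{eq:jump} of the Polyakov loop.

The lump is centered at $t=0$. To see this, combine $(t,x)\to(-t,-x)$ with a
constant color rotation that takes each $\Omega_j$ to a multiple of
$\Omega_j^{-1}$. This maps $A$ to another solution of charge $1/N$, and it
replaces $\Phi(z)$ by $-\Phi(-z)$ up to a shift of $z$. The mean of $\Phi$ stays
zero. By the theorem the two solutions have the same profile, so $q(-t)=q(t)$.

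\emph{The cubic box.}
For a cube of side $L$, the lowest waves are $p=\pm b_1/N$ and $\pm b_2/N$, with
$|p|=m_0=2\pi/(NL)$. For them we can take $|w|=m_0$, $\tau=iN$, $\delta_p/w=i$
and $s_2=1/N$. Equation~\eqref{eq:c} gives $|c_{p,1}|=\mathcal A_N/L$, where
\begin{equation}
\mathcal A_N=\frac2N\,e^{-\pi/N}\sinh\pi\,\prod_{n\ge1}
\frac{(1-e^{-2\pi(Nn-1)})(1-e^{-2\pi(Nn+1)})}{(1-e^{-2\pi Nn})^2}.
\end{equation}
The leading part of $A$ is the sum of $\frac12\bar\eps_pc_{p,1}Z_p$ over these
four momenta, and the next shell has length $\sqrt2m_0$. With $\bar P$ the
spatial average of the Polyakov loop, we obtain
\begin{align}
q(t)&=\frac{2\mathcal A_N^2}{NL}\,e^{-2m_0|t|}+O(e^{-2\sqrt2m_0|t|}),
&|t|&\to\infty,\\
\bar P(t)&=1-\tfrac12\mathcal A_N^2\,e^{-2m_0t}+O(e^{-2\sqrt2m_0t}),
&t&\to+\infty .
\end{align}
For SU($3$), $\mathcal A_3\approx2.7018$, so that
\begin{equation}
q(t)\simeq\frac{4.866}{L}\,e^{-4\pi|t|/3L},\qquad
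\bar P(t)\simeq1-3.650\,e^{-4\pi t/3L}.
\end{equation}

\emph{Comparison with published data.}
The following check is not used in the proof. Reference~\cite{GG} tabulates the
temporal-gauge field for SU($2$) on the unit cube with flux $(1,1,1)$. There
$\Lambda$ is generated by $\pi(0,1,1)$ and its permutations, and we may take
$d=\pi(1,1,1)$. Equation~\eqref{eq:c} gives $|c_{p,1}|\approx1.350$ for
$|p|=\sqrt2\pi$ and $|c_{p,1}|\approx1.260$ for $|p|=\sqrt6\pi$.

Write $A_j=A_j^a\sigma_a/2$ and use the spatial origin and overall sign of
Ref.~\cite{GG}. Let $f_1$ and $f_2$ be the coefficients of
$\cos\pi x_2\cos\pi x_3$ and $\cos2\pi x_1\cos\pi x_2\cos\pi x_3$ in $A_1^1$.
The first two terms of each series are
\[
f_1\simeq5.40\,e^{-\sqrt2\pi t}-4.38\,e^{-2\sqrt2\pi t},\qquad
f_2\simeq5.82\,e^{-\sqrt6\pi t}-6.56\,e^{-2\sqrt2\pi t}.
\]
In terms of the fit parameters in Table~1 of Ref.~\cite{GG},
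$f_1=q_1(1+q_3/2)^2$ and $f_2=q_2f_1$, at distance $t=(15-n_t)/11$ from the
center. The values agree within the quoted errors, with nothing adjusted:
\begin{center}
\begin{tabular}{c|cccc}
$t$ & $9/11$ & $8/11$ & $7/11$ & $6/11$\\\hline
$f_1$, two terms & 0.139 & 0.207 & 0.304 & 0.444\\
$f_1$, Ref.~\cite{GG} & 0.14(1) & 0.21(1) & 0.31(1) & 0.45(1)\\\hline
$f_2$, two terms & 0.006 & 0.011 & 0.020 & 0.036\\
$f_2$, Ref.~\cite{GG} & 0.007(3) & 0.013(6) & 0.022(6) & 0.041(5)
\end{tabular}
\end{center}

\section{Summary and future works}\label{sec:summary}

We have obtained the fractional instanton of charge $1/N$ on twisted
$\R\times\T^3$ exactly, for all $N$ and all flat tori. Its spectral curves are
the theta quotients~\eqref{eq:X}. Their inverse functions are the profiles of
plane waves whose superposition~\eqref{eq:K} is the instanton.
Equations~\eqref{eq:ML} and~\eqref{eq:Borel} give the field at every point. For
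$N=3$ this is the continuum solution that corresponds to an isolated lump of
charge $1/3$ in Ref.~\cite{Itou}.

The formula is an infinite series, and we represent the core by summing it. We
have not computed the best value of $t_0$ or the largest $\kappa$ allowed in
Eq.~\eqref{eq:Borel}; Eq.~\eqref{eq:ML} needs neither. The result is classical
and says nothing about how often such lumps occur in a Monte Carlo ensemble. We
close with three directions.

\medskip\noindent\textbf{Higher charges.}
Applying the theorem to the torus with third period $\lambda_3/j$ gives an
explicit solution of every charge $j/N$ on the original torus. The general
solution of that charge has $4j$ moduli and a nonabelian Nahm transform. Its
profiles remain to be found.

\medskip\noindent\textbf{Bions.}
The force between a distant instanton and anti-instanton is expected to be
governed by the overlap of their tails. The amplitudes $c_{p,1}$, with their
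phases, are the input for that calculation in the $Q=0$ sector.

\medskip\noindent\textbf{The one-loop weight.}
The semiclassical density of fractional instantons also requires the
fluctuation determinant. The explicit background may make it accessible.

\end{document}
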